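\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rational M\"untz approximation]
{A Jackson theorem for rational M\"untz approximation with arbitrary exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 41A20; Secondary 41A25, 41A30}
\keywords{M\"untz space, rational approximation, Newman's problem, Blaschke product, Ganelius points}

\begin{abstract}
We consider approximation on $[0,1]$ by quotients of linear combinations of $N$ prescribed powers $x^{\lambda}$. We prove that every continuous function $f$ can be approximated with error at most $12\,\omega(f,1/N)$, whatever the $N$ distinct real exponents are. This answers a question of D.~J.~Newman. The approximants are built from generalized Blaschke products in a M\"untz space, which separate the two sides of a point at least as well as ordinary Blaschke products do. We also obtain estimates, independent of the exponents, in $L^p$, for Sobolev functions, and for functions of bounded variation. For a jump, the Ganelius points give the exact root-exponential order of the error for the worst choice of exponents.
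\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is approximation on $[0,1]$ by functions of the form
\begin{equation}\label{eq:quot}
\frac{\sum_{\lambda\in\Lambda}a_\lambda x^{\lambda}}{\sum_{\lambda\in\Lambda}b_\lambda x^{\lambda}},
\end{equation}
where $\Lambda$ is a prescribed set of $N$ real numbers. For linear combinations of powers, M\"untz's theorem shows that even density depends on the growth of the exponents. For the quotients \eqref{eq:quot} no such condition is needed, as was discovered by Somorjai~\cite{Som} and by Bak and Newman~\cite{BN}.

Newman~\cite{New79} asked whether the rate of approximation is also independent of the exponents. Let $E(f,\Lambda)$ be the least uniform error of \eqref{eq:quot}, and let $\omega(f,\cdot)$ be the modulus of continuity of $f$. The question is whether
\begin{equation}\label{eq:newman}
E(f,\Lambda)\le C\,\omega(f,1/N)
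\end{equation}
holds with an absolute constant $C$. For $\Lambda=\{0,1,\dots,N-1\}$ this follows from Jackson's theorem, and it has been established for some other classes of exponents (see Section~\ref{sec:known}). To our knowledge, the general case has remained open. One difficulty is that the quotients \eqref{eq:quot} are not closed under addition or multiplication, so simple approximants cannot be combined in the usual way.

We prove \eqref{eq:newman} with $C=12$ for every $\Lambda$. Our construction resembles the method of Tanaka, Okayama, and Sugihara~\cite{TOS} for optimal approximation in weighted Hardy spaces. They adapt the Blaschke product to their function space and build the basis functions from it. The error analysis then reduces to a real inequality for $\prod_k|s-a_k|/|s+a_k|$ with well-chosen points $a_k$. In a M\"untz space there is no conformal map to transplant the product, and we use a correlation inequality. It shows that the quotient of two M\"untz polynomials with prescribed zeros is a Blaschke product times a monotone factor, and that this factor always acts in our favor.

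Section~\ref{sec:pre} fixes the notation and reviews earlier results. Section~\ref{sec:main} states the main theorems and derives \eqref{eq:newman} from three lemmas. Two of these are proved in Section~\ref{sec:lemmas}, and the correlation inequality is proved in Appendix~\ref{sec:app}. Section~\ref{sec:sing} treats functions with singularities, Section~\ref{sec:sharp} shows that the order $1/N$ is sharp, and Section~\ref{sec:concl} contains concluding remarks.

\section{Mathematical preliminaries and existing results}\label{sec:pre}

\subsection{Rational M\"untz functions}

Throughout, $\Lambda$ is a set of $N\ge1$ distinct real numbers, and all functions are real-valued.

\begin{defn}
Let $M(\Lambda)$ be the real span of $\{x^\lambda\mid\lambda\in\Lambda\}$ on $(0,1]$, and let
\[
\mathcal R(\Lambda):=\{P/Q\mid P,Q\in M(\Lambda),\ Q>0\text{ on }(0,1]\}.
\]
With $\|\cdot\|_p$ denoting the norm of $L^p(0,1)$, we set
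\[
E(f,\Lambda)_p:=\inf_{R\in\mathcal R(\Lambda)}\|f-R\|_p,\qquad E(f,\Lambda):=E(f,\Lambda)_\infty .
\]
\end{defn}

The class $\mathcal R(\Lambda)$ contains the constants, and its bounded elements extend continuously to $x=0$. We recall that a nontrivial combination of $N$ powers has at most $N-1$ zeros in $(0,\infty)$, counted with multiplicity.

It is convenient to use the variable $y\in[0,1]$ given by
\begin{equation}\label{eq:X}
x=X(y):=\ee^{1-1/y},\qquad X(0):=0.
\end{equation}
The map $X$ is an increasing bijection of $[0,1]$, and
\begin{equation}\label{eq:lip}
0\le X'(y)\le 4/\ee<3/2 .
\end{equation}
We regard the elements of $M(\Lambda)$ as functions of $y\in(0,1]$ without changing their names, and we write $F:=f\circ X$.

\subsection{Density and known rates}\label{sec:known}

Somorjai~\cite{Som} proved that the quotients \eqref{eq:quot} are dense in $C[0,1]$ when the exponents form a sequence tending to infinity. Bak and Newman~\cite{BN} extended this to every sequence of distinct nonnegative exponents; see also Zhou~\cite{Zho}.

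Bak~\cite{Bak} obtained \eqref{eq:newman} for exponents with growing gaps, $\lambda_k-\lambda_{k-1}\ge k$. Estimates for further classes were given by von Golitschek and Leviatan~\cite{GL}, among others. All proofs of \eqref{eq:newman} known to us place a condition on the exponents.

For ordinary rational functions much more is known. The order $1/N$ is attained when $f'\in L^p$ with $p>1$, and the order $(\log N)/N$ is attained for H\"older functions of bounded variation. We refer to~\cite{PP} for these results and their history.

\subsection{Blaschke products and the Ganelius points}

\begin{defn}\label{def:B}
Let $\tau>0$. By a \emph{Blaschke product of degree $\nu$ centered at $\tau$} we mean a function
\begin{equation}\label{eq:B}
B(y)=\prod_{k=1}^{\nu}\frac{(v_k-y)(\tau-u_k)}{(y-u_k)(v_k-\tau)},\qquad 0<u_k<\tau<v_k .
\end{equation}
\end{defn}

Thus $B(\tau)=1$. If $u_k=\tau-a_k$ and $v_k=\tau+a_k$, then $B(\tau+s)=\prod_k(a_k-s)/(a_k+s)$. Products of this kind entered rational approximation with Newman's work on $|x|$~\cite{New64}.

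An optimal choice of the $a_k$ goes back to Ganelius~\cite{Gan} and was modified by Jang and Haber~\cite{JH}. For $r>0$ and a large integer $n$, put $n_0:=n-\lceil\frac\pi4\sqrt{nr}\,\rceil$ and $\psi(u):=\exp(\pi\sqrt{u/r})$. The modified Ganelius points are
\begin{equation}\label{eq:ak}
a_k:=\begin{cases}
\psi(k-1)/\psi(n_0) & (1\le k\le n_0),\\
\psi(n_0-1/2)/\psi(n_0) & (k=n_0+1),\\
1-\dfrac{k-n_0-1}{5(n-n_0-1)} & (n_0+2\le k\le n).
\end{cases}
\end{equation}
They lie in $(0,1)$. The following estimate was proved in~\cite{JH} for $r<1$ and in~\cite{TOS} for all $r$.

\begin{thm}[{\cite[Theorem 4.2]{TOS}}]\label{thm:gan}
For every $r>0$ there is a constant $C_r$ such that, for all large $n$, the points \eqref{eq:ak} satisfy
\[
\max_{0\le s\le1}\ s^r\prod_{k=1}^n\left|\frac{s-a_k}{s+a_k}\right|\le C_r\exp(-\pi\sqrt{rn}).
\]
\end{thm}

\subsection{Contribution of this paper}

We remove all conditions on the exponents from \eqref{eq:newman} and prove the analogous estimate in $L^p$ (Theorem~\ref{thm:main}). We then show that the two rates for ordinary rational functions quoted above hold for every $\Lambda$ (Theorem~\ref{thm:sob}). Finally, we transfer Theorem~\ref{thm:gan} to every M\"untz space (Theorem~\ref{thm:jump}). All three results come from one construction, given in Lemma~\ref{lem:chain}.

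\section{An approximation formula by generalized Blaschke products}\label{sec:main}

\subsection{Main results}

For $f\in L^p(0,1)$, let $\omega(f,\delta)_p$ be the supremum of $\|f(\cdot+u)-f\|_{L^p(0,1-u)}$ over $0<u\le\delta$.

\begin{thm}\label{thm:main}
For every set $\Lambda$ of $N$ distinct real numbers and every $f\in C[0,1]$,
\begin{equation}\label{eq:main}
E(f,\Lambda)\le 12\,\omega(f,1/N).
\end{equation}
Moreover, for $1\le p<\infty$ and $f\in L^p(0,1)$, we have $E(f,\Lambda)_p\le C\,\omega(f,1/N)_p$ with an absolute constant $C$.
\end{thm}

\begin{thm}\label{thm:sob}
Let $\Lambda$ be any set of $N$ distinct real numbers.
\begin{enumerate}
\item[(a)] If $f$ is absolutely continuous, $f'\in L^p(0,1)$, $1<p<\infty$, and $p'=p/(p-1)$, then
\[
E(f,\Lambda)\le 240\,p'\,\|f'\|_p/N .
\]
\item[(b)] If $f\in C[0,1]$ has total variation $V<\infty$, then for all positive integers $m,k$ with $2m(k+3)\le N$,
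\[
E(f,\Lambda)\le 8V/m+\omega(f,2^{1-k}).
\]
\end{enumerate}
\end{thm}

Part (a) gives the order $1/N$ for functions with algebraic singularities, such as $|x-\xi|^\alpha$ with $\alpha>0$. If $f$ in (b) is H\"older continuous of order $\alpha$, the choice $k=\lceil\alpha^{-1}\log_2N\rceil$ gives the order $(\log N)/N$.

For $0<\xi<1$ and $r>0$, we measure the approximation of a jump by
\[
J_r(\xi,\Lambda):=\inf_{R\in\mathcal R(\Lambda)}\ \sup_{0<x\le1}|x-\xi|^r\,|\sgn(x-\xi)-R(x)|.
\]

\begin{thm}\label{thm:jump}
For every $r>0$ there is a constant $C_r'$ such that, for all $N$ and $\xi$,
\[
\min\{\xi,1-\xi\}^r\,\ee^{-\pi\sqrt{rN}}
\le\sup_{\#\Lambda=N}J_r(\xi,\Lambda)
\le C_r'\,\ee^{-\pi\sqrt{rN}} .
\]
The lower bound already holds for $\Lambda=\{0,1,\dots,N-1\}$.
\end{thm}

In other words, up to a constant factor, no set of exponents resolves a jump worse than the integers do.

\subsection{Reduction of Theorem~\ref{thm:main} to three lemmas}

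The first lemma describes M\"untz polynomials with prescribed zeros.

\begin{lem}\label{lem:G}
Let $\Lambda$ consist of $n+1$ distinct real numbers. There is a positive continuous function $G(y;\eta)$ of $y\in(0,1]$ and $\eta=(\eta_1,\dots,\eta_n)\in(0,\infty)^n$ with the following properties.
\begin{enumerate}
\item[(a)] For each $\eta$, the function $G(y;\eta)\prod_{k=1}^n(y-\eta_k)$ belongs to $M(\Lambda)$.
\item[(b)] If $\eta_k\le\eta_k'$ for all $k$, then $G(y;\eta')/G(y;\eta)$ is nonincreasing in $y$.
\end{enumerate}
\end{lem}

Next we fix a partition $0=\tau_0<\tau_1<\dots<\tau_m=1$ and put
\[
I_j:=[\tau_{j-1},\tau_j]\setminus\{0\},\qquad h_j:=\tau_j-\tau_{j-1}\qquad(1\le j\le m).
\]
The quotients $Q_l/Q_{l+1}$ in the second lemma are our generalized Blaschke products.

\begin{lem}\label{lem:chain}
For $1\le l<m$, let $B_l$ be a Blaschke product centered at $\tau_l$, and suppose that the sum of their degrees is less than $N$. Then there are $Q_1,\dots,Q_m\in M(\Lambda)$ such that $Q_i>0$ on $I_i$ for each $i$, and
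\begin{equation}\label{eq:ratio}
Q_l/Q_{l+1}=B_l\,g_l\qquad(1\le l<m),
\end{equation}
where $g_l$ is positive, continuous, and nonincreasing on $(0,1]$, with $g_l(\tau_l)=1$. If each $B_l$ is the square of a product \eqref{eq:B}, then every $Q_j$ is nonnegative.
\end{lem}

Given such nonnegative $Q_j$, we define our approximation formula by
\begin{equation}\label{eq:formula}
f\approx\tilde f:=\sum_{j=1}^mF(\tau_j)\,\phi_j,\qquad
\phi_j:=\frac{Q_j}{Q_1+\dots+Q_m}.
\end{equation}
The denominator is positive on $(0,1]$, so $\tilde f\in\mathcal R(\Lambda)$. Convex combinations of this form are familiar from~\cite{She, Som}; the point here is the choice of the $Q_j$.

\begin{lem}\label{lem:unity}
Let $h\ge\max_jh_j$ and $K_l:=\lfloor\log_2(h/\min\{h_l,h_{l+1}\})\rfloor$. Suppose that
\begin{equation}\label{eq:budget}
2\sum_{l=1}^{m-1}(K_l+1)<N .
\end{equation}
Then nonnegative $Q_j$ as in Lemma~\ref{lem:chain} can be chosen so that
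\begin{equation}\label{eq:decay}
\phi_j(y)\le\frac{4}{k^2(k+1)^2}\qquad(y\in I_i,\ k=|i-j|\ge1).
\end{equation}
With this choice, every $f\in C[0,1]$ satisfies
\begin{equation}\label{eq:osc}
\|f-\tilde f\|_\infty\le4\max_j\osc(F,I_j),
\end{equation}
where $\osc(F,I):=\sup_IF-\inf_IF$.
\end{lem}

These lemmas yield Theorem~\ref{thm:main} as follows. Take $m=\lceil N/2\rceil$, $\tau_j=j/m$, and $h=1/m$. Then all $K_l$ vanish and $2(m-1)<N$, so \eqref{eq:budget} holds. By \eqref{eq:lip}, each interval $X(I_j)$ has length at most $3/N$. Hence \eqref{eq:osc} gives
\[
E(f,\Lambda)\le4\,\omega(f,3/N)\le12\,\omega(f,1/N).
\]

For the $L^p$ estimate we keep the same partition. Let $g$ be absolutely continuous, extend $g'$ by zero outside $[0,1]$, and let $\tilde g$ be given by \eqref{eq:formula}. If $x\in X(I_i)$ and $k=|i-j|$, then $|x-X(\tau_j)|\le3(k+1)/N$. Put $w_0:=1$ and $w_k:=8/(k^2(k+1)^2)$ for $k\ge1$. By \eqref{eq:decay},
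\[
|g(x)-\tilde g(x)|\le\sum_{k\ge0}w_k\int_{|u|\le3(k+1)/N}|g'(x+u)|\,\dd u .
\]
Minkowski's inequality now gives
\[
\|g-\tilde g\|_p\le\frac6N\sum_{k\ge0}(k+1)w_k\,\|g'\|_p\le\frac{37}{N}\|g'\|_p .
\]
By~\cite[Chapter~6, Theorem~2.4]{DL}, for each $f\in L^p(0,1)$ there is an absolutely continuous $g$ with $\|f-g\|_p+N^{-1}\|g'\|_p\le C\,\omega(f,1/N)_p$, where $C$ is absolute. This completes the proof of Theorem~\ref{thm:main}.

\section{Proofs of Lemmas~\ref{lem:chain} and~\ref{lem:unity}}\label{sec:lemmas}

\subsection{Proof of Lemma~\ref{lem:chain}}

Let $n<N$ be the sum of the degrees. We apply Lemma~\ref{lem:G} to the $n+1$ smallest elements of $\Lambda$. Denote the parameters of $B_l$ in \eqref{eq:B} by $u_{lk}$ and $v_{lk}$. For $1\le j\le m$, let $\eta^{j}$ be the vector, indexed by the $n$ pairs $(l,k)$, whose entry is $u_{lk}$ if $l<j$ and $v_{lk}$ if $l\ge j$. Define
\begin{equation}\label{eq:Qj}
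Q_j(y):=c_j\,G(y;\eta^j)
\prod_{l<j}\prod_k\frac{y-u_{lk}}{\tau_l-u_{lk}}\
\prod_{l\ge j}\prod_k\frac{v_{lk}-y}{v_{lk}-\tau_l},
\end{equation}
where the positive constants $c_j$ are determined by
\[
c_1=1,\qquad c_{l+1}G(\tau_l;\eta^{l+1})=c_l\,G(\tau_l;\eta^l).
\]
By Lemma~\ref{lem:G}(a), $Q_j\in M(\Lambda)$.

If $y\in I_i$, then $u_{lk}<\tau_l\le y$ for $l<i$, and $y\le\tau_l<v_{lk}$ for $l\ge i$. Thus every factor of $Q_i(y)$ is positive. Next, \eqref{eq:ratio} holds with
\[
g_l(y):=\frac{c_l\,G(y;\eta^l)}{c_{l+1}G(y;\eta^{l+1})},
\]
and $g_l(\tau_l)=1$. The vector $\eta^{l}$ arises from $\eta^{l+1}$ by increasing the entries $u_{lk}$ to $v_{lk}$, so $g_l$ is nonincreasing by Lemma~\ref{lem:G}(b). Finally, if every $B_l$ is a square, then the linear factors in \eqref{eq:Qj} occur in equal pairs, and $Q_j\ge0$. \qed

\begin{rem}
The function $Q_j$ combines $n+1$ powers and, by its formula in Appendix~\ref{sec:app}, has $n$ zeros in $0<x<\infty$. Hence none of its coefficients vanishes. If $Q_j\ge0$, the coefficient of the lowest power is positive. In the classical case $\min\Lambda=0$, the denominator in \eqref{eq:formula} is therefore positive at $x=0$ as well.
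\end{rem}

\subsection{Proof of Lemma~\ref{lem:unity}}

We begin with a single factor. For $\tau,a>0$, put $d:=\min\{a,3\tau/4\}$ and
\[
\beta_{\tau,a}(y):=\frac{(\tau+a-y)\,d}{(y-\tau+d)\,a}.
\]
This is a product \eqref{eq:B} of degree one. The number $d$ keeps its pole positive. Let $\gamma_{\tau,a}(y)$ stand for $|\beta_{\tau,a}(y)|$ if $y\ge\tau$, and for $1/|\beta_{\tau,a}(y)|$ if $0<y\le\tau$. We claim that, with $s=|y-\tau|$,
\begin{equation}\label{eq:one}
\gamma_{\tau,a}(y)\le\max\left\{\frac{|a-s|}{a+s},\ \frac13\right\}\le1 .
\end{equation}
For $y\ge\tau$, we have
\[
\gamma_{\tau,a}(y)=\frac{|a-s|}{a}\cdot\frac{d}{d+s}\le\frac{|a-s|}{a+s},
\]
because $d\le a$. For $0<y\le\tau$, we have
\[
\gamma_{\tau,a}(y)=\frac{|d-s|}{d}\cdot\frac{a}{a+s}.
\]
This equals $|a-s|/(a+s)$ if $d=a$. If $d=3\tau/4<a$, then $|d-s|/d\le(a-s)/a$ for $s\le d$, and $|d-s|/d\le1/3$ for $d<s<\tau$. Thus \eqref{eq:one} holds.

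We now apply Lemma~\ref{lem:chain} with
\[
B_l:=\prod_{\nu=0}^{K_l}\beta_{\tau_l,\,2^{-\nu}h}^{\,2},
\]
which is allowed by \eqref{eq:budget}. Let $y\in I_i$. We have $g_l(y)\le1$ for $l<i$ and $g_l(y)\ge1$ for $l\ge i$. Hence \eqref{eq:ratio} yields
\begin{equation}\label{eq:tele}
\phi_j(y)\le\frac{Q_j(y)}{Q_i(y)}\le\prod_l\Gamma_l(y),\qquad
\Gamma_l:=\prod_{\nu=0}^{K_l}\gamma_{\tau_l,\,2^{-\nu}h}^{\,2},
\end{equation}
where $l$ runs from $\min\{i,j\}$ to $\max\{i,j\}-1$.

Let $\tau_l$ be the $q$th partition point counted from $I_i$, so that $l=i+q-1$ or $l=i-q$. Put $s=|y-\tau_l|$; then $s\le qh$. For $q=1$ we only use $\Gamma_l(y)\le1$. For $q\ge2$, the segment between $y$ and $\tau_l$ contains one of the two intervals adjacent to $\tau_l$, so $s\ge\min\{h_l,h_{l+1}\}$. There are two cases.

If $s\le h$, then $\nu:=\lfloor\log_2(h/s)\rfloor$ is at most $K_l$, and $a=2^{-\nu}h$ satisfies $s\le a<2s$. By \eqref{eq:one}, $\gamma_{\tau_l,a}(y)\le1/3\le(q-1)/(q+1)$.

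If $h<s\le qh$, then \eqref{eq:one} with $a=h$ gives $\gamma_{\tau_l,h}(y)\le(q-1)/(q+1)$.

The remaining factors are at most $1$, so $\Gamma_l(y)\le((q-1)/(q+1))^2$ in both cases. With $k=|i-j|$, it follows from \eqref{eq:tele} that
\[
\phi_j(y)\le\prod_{q=2}^k\left(\frac{q-1}{q+1}\right)^2=\frac4{k^2(k+1)^2}.
\]
This is \eqref{eq:decay}.

Finally, let $D:=\max_j\osc(F,I_j)$. For $y\in I_i$ we have $|F(y)-F(\tau_j)|\le(1+|i-j|)D$. Since $\phi_j\ge0$ and $\sum_j\phi_j=1$, the error at $y$ is at most
\[
D\Bigl(1+\sum_{j\ne i}|i-j|\,\phi_j(y)\Bigr)
\le D\Bigl(1+\sum_{k\ge1}\frac8{k(k+1)^2}\Bigr)
=\Bigl(17-\frac{4\pi^2}{3}\Bigr)D\le4D .
\]
This proves \eqref{eq:osc}. \qed

\section{Functions with singularities}\label{sec:sing}

\subsection{Proof of Theorem~\ref{thm:sob}}

We may assume that $f$ is not constant. In both parts we choose a function $\rho\ge1$ on $[0,1]$ with $A:=\int_0^1\rho\le2$, and we take the partition for which $\int_{I_j}\rho=A/m$ for all $j$. Then $h_j\le h:=2/m$.

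(a) If $N<10p'$, a constant approximant suffices. Otherwise let $m:=\lfloor N/(10p')\rfloor$, so that $m\ge N/(20p')$. By \eqref{eq:lip}, $\|F'\|_p\le\frac32\|f'\|_p$. We take $\rho:=1+|F'|/\|F'\|_p$. Then $\|\rho\|_p\le2$, and
\[
\osc(F,I_j)\le2\|F'\|_p/m\le3\|f'\|_p/m .
\]
Since $\int_{I_j}\rho\ge1/m$, H\"older's inequality gives $(mh_j)^{1-p}\le m\int_{I_j}\rho^p$. By the concavity of the logarithm,
\[
\frac{p-1}{m}\sum_{j=1}^m\log_2\frac1{mh_j}\le\log_2\int_0^1\rho^p\le p .
\]
Therefore $\sum_j\log_2(h/h_j)\le m(1+p')$. Because $K_l\le\log_2(h/h_l)+\log_2(h/h_{l+1})$, we obtain
\[
2\sum_{l=1}^{m-1}(K_l+1)\le2(m-1)+4m(1+p')<10p'm\le N .
\]
Lemma~\ref{lem:unity} now gives $E(f,\Lambda)\le12\|f'\|_p/m\le240p'\|f'\|_p/N$.

(b) Let $F_1$ be the piecewise linear interpolant of $F$ at the multiples of $2^{-k}$. Then
\[
\|F-F_1\|_\infty\le\omega(f,2^{1-k}),\qquad \|F_1'\|_1\le V,\qquad |F_1'|\le2^kV .
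\]
We take $\rho:=1+|F_1'|/V$, so that $\rho\le2^{k+1}$. Then $h_j\ge2^{-k-1}/m$, and hence $K_l+1\le k+3$. Thus \eqref{eq:budget} holds. Since $\osc(F_1,I_j)\le2V/m$, Lemma~\ref{lem:unity} approximates $F_1\circ X^{-1}$ with error at most $8V/m$. \qed

\subsection{Proof of the upper bound in Theorem~\ref{thm:jump}}

For bounded $N$ the approximant $R=0$ suffices, so we assume that $N$ is large in terms of $r$. Let $a_1,\dots,a_n$ be the points \eqref{eq:ak} with $n=N-1$, and put
\[
b(s):=\prod_{k=1}^n\frac{a_k-s}{a_k+s},\qquad
\theta:=\tanh\frac{\pi}{2\sqrt r}<1 .
\]
We first check that
\begin{equation}\label{eq:theta}
b(s)\ge-\theta\qquad(0\le s\le1).
\end{equation}
For large $n$ the smallest point is $a_1$, so $b(s)\ge0$ for $s\le a_1$. Consecutive terms of the increasing sequence $a_1,\dots,a_{n_0},1$ have ratio at most $\ee^{\pi/\sqrt r}$. Hence, for $a_1\le s\le1$, one factor of $b(s)$ has modulus at most $\theta$. The others have modulus at most $1$, which gives \eqref{eq:theta}.

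Let $\tau:=X^{-1}(\xi)$ and $s(y):=(y-\tau)/(y+\tau)\in(-1,1)$. Then $B(y):=b(s(y))$ is a product \eqref{eq:B} centered at $\tau$, with
\[
u_k=\tau\,\frac{1-a_k}{1+a_k},\qquad v_k=\tau\,\frac{1+a_k}{1-a_k}.
\]
We apply Lemma~\ref{lem:chain} with $m=2$, $\tau_1=\tau$, and $B_1=B$. Define $W:=Q_2/Q_1$ on $I_1$ and $W:=Q_1/Q_2$ on $I_2$. By \eqref{eq:ratio} and the identity $b(-s)=1/b(s)$,
\[
W(y)=\kappa(y)\,b(|s(y)|)\qquad\text{with }0<\kappa(y)\le1 .
\]
Thus $W\ge-\theta$ by \eqref{eq:theta}, and $Q_1+Q_2=(1+W)Q_i>0$ on $I_i$ for $i=1,2$. Therefore
\[
R:=\frac{Q_2-Q_1}{Q_2+Q_1}\in\mathcal R(\Lambda),
\]
and for $x=X(y)\ne\xi$,
\[
|\sgn(x-\xi)-R|=\frac{2|W|}{1+W}\le\frac{2}{1-\theta}\,\bigl|b(|s(y)|)\bigr| .
\]
By \eqref{eq:lip}, $|x-\xi|\le\frac32|y-\tau|\le3|s(y)|$. Theorem~\ref{thm:gan} now gives
\[
J_r(\xi,\Lambda)\le\frac{2\cdot3^rC_r}{1-\theta}\,\ee^{-\pi\sqrt{r(N-1)}} .
\]
Since $\sqrt N-\sqrt{N-1}\le1$, the upper bound follows. \qed

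\subsection{Proof of the lower bound in Theorem~\ref{thm:jump}}

This part is Newman's classical argument~\cite{New64}, which we include for completeness. Let $\Lambda=\{0,\dots,N-1\}$. After the substitution $x=\xi+s\min\{\xi,1-\xi\}$, it suffices to prove the following. If a rational function $R$ of degree at most $N-1$ satisfies $|s|^r|\sgn s-R(s)|\le\varepsilon<1$ on $(-1,1)$, then $\varepsilon\ge\ee^{-\pi\sqrt{rN}}$.

Let $T:=(1-R)/(1+R)$. For $\varepsilon^{1/r}<s<1$, both $|T(s)|$ and $1/|T(-s)|$ are at most $\varepsilon s^{-r}$. On the other hand, $|T(s)/T(-s)|$ is a product of at most $2(N-1)$ factors $|s-z|/|s+z|$ with complex $z\neq0$. Each factor is at least $\bigl|s-|z|\bigr|/(s+|z|)$. The logarithm of this last quantity is nonpositive, and its integral over $(0,\infty)$ against $\dd s/s$ equals $-\pi^2/2$. Hence
\[
-(N-1)\pi^2\le\int_{\varepsilon^{1/r}}^1\log\left|\frac{T(s)}{T(-s)}\right|\frac{\dd s}{s}
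\le2\int_{\varepsilon^{1/r}}^1\log(\varepsilon s^{-r})\,\frac{\dd s}{s}
=-\frac{(\log\varepsilon)^2}{r},
\]
which is the required inequality. \qed

\section{Sharpness of the rate}\label{sec:sharp}

The order $1/N$ cannot be improved for any $\Lambda$. Nor can additional smoothness of $f$ improve it uniformly in $\Lambda$.

\begin{thm}\label{thm:sharp}
\textup{(a)} For every $\Lambda$ with $N$ elements, there is a function $f$ with Lipschitz constant $1$ such that $E(f,\Lambda)\ge\frac12\,\omega(f,1/N)=1/(2N+2)$.

\textup{(b)} For every $N$, there is a set $\Lambda$ with $N$ elements such that $E(f,\Lambda)\ge1/(17N)$ for $f(x)=x$.
\end{thm}

\begin{proof}
(a) Let $f$ be piecewise linear with the values $(-1)^j/(2N+2)$ at $j/(N+1)$, $0\le j\le N+1$. If $P/Q\in\mathcal R(\Lambda)$ had error less than $1/(2N+2)$, then $P$ would change sign $N$ times in $(0,1)$. This is impossible.

(b) Let the elements of $\Lambda$ be at least $L$ apart, where $L$ is large, and put $\varepsilon:=N\ee^{-L/(3N)}$. Suppose that a quotient $P/Q$ as in \eqref{eq:quot} has error at most $1$, so that $|P|\le2Q$. Write $t=\log x$ and $c_\lambda:=\max\{|a_\lambda|,|b_\lambda|\}$.

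For each $\mu\in\Lambda$, the set of $t$ at which $c_\mu\ee^{\mu t}$ is the largest of the numbers $c_\lambda\ee^{\lambda t}$ is an interval, possibly empty. Hence one index $\mu$ is maximal on a subinterval of $[-1,0]$ of length $1/N$. We normalize $c_\mu=1$. On the middle third of this subinterval,
\[
|x^{-\mu}P-a_\mu|\le\varepsilon,\qquad|x^{-\mu}Q-b_\mu|\le\varepsilon .
\]
If $\varepsilon\le1/9$, the inequality $|P|\le2Q$ forces $|b_\mu|\ge1/3$. Thus $P/Q=a_\mu/b_\mu+O(\varepsilon)$ there, with an absolute implied constant. On the same middle third, $x$ varies by at least $1/(3\ee N)$. The error is therefore at least $1/(6\ee N)-O(\varepsilon)$, which exceeds $1/(17N)$ when $L$ is large.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

We have answered Newman's question by constructing the formula \eqref{eq:formula}, whose error bound does not involve the exponents. They enter only through the factors $g_l$ in \eqref{eq:ratio}, and these factors can only improve the localization of the basis functions. For the same reason, the Ganelius estimate of~\cite{TOS} carries over to every M\"untz space with no loss in the exponent.

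Some questions remain. By Theorems~\ref{thm:main} and~\ref{thm:sharp}, the best constant in \eqref{eq:newman} lies between $1/2$ and $12$, and we have not determined it. It would also be interesting to characterize the sets $\Lambda$ for which smooth functions are approximated faster than $1/N$, and to find the order of $J_r(\xi,\Lambda)$ for an individual $\Lambda$.

\appendix

\section{Proof of Lemma~\ref{lem:G}}\label{sec:app}

We combine two known tools. The first is the representation of an exponential determinant as an integral over Gelfand--Tsetlin patterns, which is the continuous form of the tableau formula for Schur functions (compare~\cite{Bar}). We rederive it below. The second is the four functions theorem. Related inequalities for Schur functions appear in~\cite{KT, LPP}, and we claim no novelty for this way of obtaining them.

The symbols $\vee$ and $\wedge$ denote the coordinatewise maximum and minimum.

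\begin{thm}[{\cite{AD}; in this form \cite[Theorem 2.1]{KR}}]\label{thm:four}
Let $f_1,\dots,f_4$ be nonnegative integrable functions on $\mathbf R^d$ such that
\[
f_1(\mu)f_2(\nu)\le f_3(\mu\vee\nu)f_4(\mu\wedge\nu)\qquad(\mu,\nu\in\mathbf R^d).
\]
Then $\int f_1\int f_2\le\int f_3\int f_4$.
\end{thm}

\subsection{Step 1: an integral representation}

In this appendix $N=n+1$ and $\Lambda=\{\lambda_1<\dots<\lambda_N\}$. We write $|\cdot|$ for the sum of the entries of a vector. Let $\Pi$ be the set of arrays $\mu=(\mu^1,\dots,\mu^{N-1})$, with $\mu^k\in\mathbf R^k$, that satisfy
\[
\mu^{k+1}_i\le\mu^k_i\le\mu^{k+1}_{i+1}\qquad(1\le i\le k\le N-1),
\]
where $\mu^N:=\lambda=(\lambda_1,\dots,\lambda_N)$. This is a compact polytope with nonempty interior, and it is closed under $\vee$ and $\wedge$. With $|\mu^0|:=0$, define
\begin{equation}\label{eq:S}
S(t_1,\dots,t_N):=\int_\Pi\exp\Bigl(\sum_{k=1}^Nt_k\bigl(|\mu^k|-|\mu^{k-1}|\bigr)\Bigr)\dd\mu .
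\end{equation}
For $N=1$ this means $S=\ee^{\lambda_1t_1}$. The function $S$ is positive and continuous. We claim that
\begin{equation}\label{eq:det}
\det\bigl(\ee^{\lambda_it_j}\bigr)_{i,j=1}^N=S(t_1,\dots,t_N)\prod_{i<j}(t_j-t_i).
\end{equation}

This is clear for $N=1$. For $N\ge2$, put $s_j=t_j-t_N$ and take the factor $\ee^{\lambda_it_N}$ out of row $i$. The last column then consists of ones. Subtracting from each row the preceding one and expanding along that column, we find that the determinant equals
\begin{align*}
&(-1)^{N-1}\ee^{t_N|\lambda|}\det\bigl(\ee^{\lambda_{i+1}s_j}-\ee^{\lambda_is_j}\bigr)_{i,j=1}^{N-1}\\
&\qquad=\prod_{j<N}(t_N-t_j)\int\ee^{t_N(|\lambda|-|z|)}\det\bigl(\ee^{z_it_j}\bigr)_{i,j=1}^{N-1}\,\dd z,
\end{align*}
where $z$ ranges over $\prod_{i<N}[\lambda_i,\lambda_{i+1}]$. Thus \eqref{eq:det} follows by induction, with $z=\mu^{N-1}$.

By \eqref{eq:det} and continuity, $S$ is symmetric in its arguments. For distinct $t_2,\dots,t_N$, expansion of the determinant along the first column shows that
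\begin{equation}\label{eq:span}
t\mapsto S(t,t_2,\dots,t_N)\prod_{j=2}^N(t-t_j)
\end{equation}
lies in the span of $\ee^{\lambda_1t},\dots,\ee^{\lambda_Nt}$. This span is finite-dimensional and hence closed under locally uniform limits. The conclusion therefore holds for all real $t_2,\dots,t_N$.

\subsection{Step 2: a correlation inequality}

Let $N\ge2$, fix $t_2,\dots,t_{N-1}$, and write $S[s,a]:=S(s,t_2,\dots,t_{N-1},a)$. We show that
\begin{equation}\label{eq:sub}
S[s,a]\,S[s',b]\le S[s',a]\,S[s,b]\qquad(s\le s',\ a\le b).
\end{equation}
Put $U(\mu):=|\mu^1|$ and $V(\mu):=|\mu^{N-1}|$. By \eqref{eq:S},
\[
S[s,a]=\ee^{a|\lambda|}\int\Phi_{s,a}(\mu)\,\dd\mu,\qquad
\Phi_{s,a}:=\mathbf 1_\Pi\,\exp(sU-aV+\ell),
\]
where $\ell$ is a linear function of $\mu$ that does not depend on $s$ or $a$.

Every linear function takes the same sum on the pair $\mu\vee\nu$, $\mu\wedge\nu$ as on the pair $\mu$, $\nu$. For $\mu,\nu\in\Pi$ we therefore have
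\begin{multline*}
\log\frac{\Phi_{s',a}(\mu\vee\nu)\,\Phi_{s,b}(\mu\wedge\nu)}{\Phi_{s,a}(\mu)\,\Phi_{s',b}(\nu)}\\
=(s'-s)\bigl(U(\mu\vee\nu)-U(\nu)\bigr)+(b-a)\bigl(V(\mu\vee\nu)-V(\mu)\bigr).
\end{multline*}
This is nonnegative, since $U$ and $V$ are nondecreasing in each coordinate. If $\mu$ or $\nu$ lies outside $\Pi$, then $\Phi_{s,a}(\mu)\Phi_{s',b}(\nu)=0$. Hence Theorem~\ref{thm:four} applies to $\Phi_{s,a}$, $\Phi_{s',b}$, $\Phi_{s',a}$, $\Phi_{s,b}$. Multiplying its conclusion by $\ee^{(a+b)|\lambda|}$ gives \eqref{eq:sub}.

Inequality \eqref{eq:sub} says that $S[\,\cdot\,,b]/S[\,\cdot\,,a]$ is nonincreasing. By the symmetry of $S$, the same holds when any one of the last $N-1$ arguments is increased. Increasing them one at a time, we conclude that
\begin{equation}\label{eq:mono}
t\mapsto\frac{S(t,t_2',\dots,t_N')}{S(t,t_2,\dots,t_N)}
\end{equation}
is nonincreasing whenever $t_j\le t_j'$ for all $j$.

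\subsection{Step 3: the change of variable}

The function $t(y):=1-1/y$ is increasing on $(0,\infty)$ and equals $\log X(y)$ on $(0,1]$. It satisfies $t(y)-t(\eta_k)=(y-\eta_k)/(y\eta_k)$. Define
\[
G(y;\eta):=y^{-n}\,S\bigl(t(y),t(\eta_1),\dots,t(\eta_n)\bigr).
\]
Then $G(y;\eta)\prod_k(y-\eta_k)$ is a constant multiple of the function \eqref{eq:span}, taken with $t=\log x$ and $t_{k+1}=t(\eta_k)$. This proves (a). Part (b) follows from the monotonicity of \eqref{eq:mono}. \qed

\end{document}
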